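\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{quest}[thm]{Question}
\newtheorem{fact}[thm]{Fact}

\numberwithin{equation}{section}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Principal symbol on Alexandrov spaces]{$C^{\ast}$-algebraic principal symbol and Egorov Theorem on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} We construct a principal symbol mapping on compact Alexandrov spaces and on Lipschitz manifolds with measurable metric, and we prove Connes Trace Theorem for it. Our main result is Egorov Theorem on an arbitrary compact Alexandrov space without boundary: the wave group acts on principal symbols as the geodesic flow. Consequently, the quantum ergodicity theorem holds on these spaces and in all bounded convex domains. In particular, almost all eigenfunctions of a generic planar convex domain equidistribute.
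\end{abstract}

\maketitle

\section{Introduction}

Many applications of the principal symbol to spectral geometry rest on three facts. The symbol is multiplicative. Its integral computes singular traces (Connes Trace Theorem \cite{Connes-action}). The wave group transports it along geodesics (Egorov Theorem). Sukochev and Zanin \cite{DAO1} showed that, on Euclidean space, the first two facts concern only the $C^{\ast}$-algebra generated by multiplication operators and Riesz transforms. Kordyukov, Sukochev and Zanin \cite{KSZ} transferred this picture to smooth compact manifolds.

An approach which is independent of the pseudodifferential calculus ought to work on spaces which have no such calculus. In this paper, we establish all three facts on Alexandrov spaces, that is, on length spaces with curvature bounded below in the sense of triangle comparison \cite{BGP}. This class contains the boundaries of all convex bodies and all Gromov-Hausdorff limits of Riemannian manifolds of fixed dimension with a common lower bound on sectional curvature. An Alexandrov space need not be a topological manifold, and its singular points can be dense.

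Throughout, $(X,d)$ is a connected space of dimension $n\geq2$ of one of two types.
\begin{enumerate}
\item[(A)] A compact Alexandrov space, with the Hausdorff measure $m.$
\item[(L)] A closed Lipschitz manifold with a measurable Riemannian metric, locally bounded and locally uniformly positive in the charts, and with the Riemannian volume $m.$
\end{enumerate}
By \cite{Sullivan}, every closed topological manifold of dimension other than $4$ admits a Lipschitz structure.

In both cases, the tangent space $T_xX$ is Euclidean for almost every $x.$ We write $SX$ for the measurable bundle of unit vectors and $\mu$ for the Liouville measure on it, that is, the product of $m$ and the spherical measure, normalised so that $\mu(SX)=1.$ Let $-\Delta$ be the operator of the form $\int|\nabla u|^2dm$ and let $\Lambda=(-\Delta)^{1/2}.$ We set $\Lambda^{-1}=0$ on constants. Let $E_{\lambda}$ be the spectral projection of $\Lambda$ for the interval $(0,\lambda]$ and let $N(\lambda)$ be its rank. For $T\in B(L_2(X)),$ set
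\[\|T\|_{\ast}=\limsup_{\lambda\to\infty}N(\lambda)^{-\frac12}\|TE_{\lambda}\|_{\HS},\]
where $\|\cdot\|_{\HS}$ is the Hilbert-Schmidt norm.

\begin{defi}\label{pi def} Let $\mathcal{P}$ be the $\ast$-algebra generated by the multiplication operators $M_f,$ $f\in L_{\infty}(X),$ and by the Riesz transforms
\[R_Vu=-i\langle V,\nabla\Lambda^{-1}u\rangle,\]
where $V$ is a bounded measurable real vector field. We say that a bounded operator $T$ belongs to $\Pi_X$ if
\[\inf_{S\in\mathcal{P}}\big(\|T-S\|_{\ast}+\|T^{\ast}-S^{\ast}\|_{\ast}\big)=0.\]
We say that $T\in\mathcal{N}_X$ if $\|T\|_{\ast}=\|T^{\ast}\|_{\ast}=0.$
\end{defi}

\begin{thm}\label{symbol thm} Let $X$ be of type (A) or (L). Then $\Pi_X$ is a $C^{\ast}$-algebra, and there is a unique $\ast$-homomorphism $\sym:\Pi_X\to L_{\infty}(SX)$ such that
\[\sym(M_f)=f,\quad \sym(R_V)(\xi)=\langle V,\xi\rangle,\quad \|\sym(T)\|_{L_2(SX)}=\|T\|_{\ast}.\]
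It fits into a short exact sequence
\[0\to\mathcal{N}_X\to\Pi_X\stackrel{\sym}{\to}L_{\infty}(SX)\to0.\]
\end{thm}

\begin{thm}\label{ctt} Let $X$ be of type (A) or (L) and let $\omega_n$ be the volume of the unit ball in $\mathbb{R}^n.$ For every normalised continuous trace $\varphi$ on $\mathcal{L}_{1,\infty}$ and every $T\in\Pi_X,$
\[\varphi\big(T(1-\Delta)^{-\frac n2}\big)=\frac{\omega_n\,m(X)}{(2\pi)^n}\int_{SX}\sym(T)\,d\mu.\]
\end{thm}

The ideal $\mathcal{N}_X$ contains all compact operators. It has to be larger, since $[M_f,R_V]$ need not be compact for a discontinuous $f,$ even on a torus. When $X$ is smooth, the algebra of \cite{KSZ} is generated by compact operators and by $M_f,$ $R_V$ with smooth $f$ and $V.$ Hence, it is contained in $\Pi_X,$ and Theorem \ref{ctt} extends Theorem 1.5 in \cite{KSZ}.

We turn to the third fact. Connes \cite{Connes-spectral} proposed to define the geodesic flow of a non-commutative space as the action on symbols of the automorphisms
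\[\alpha_t(T)=e^{it\Lambda}Te^{-it\Lambda}\]
(see also \cite{GoLe,HM}). An Alexandrov space also has geodesics in the metric sense. They can terminate at singular points, and Perelman and Petrunin \cite{PP} asked whether almost all of them are infinite when the boundary is empty. This was settled by Kapovitch, Lytchak and Petrunin \cite{KLP} together with Bru\`e, Mondino and Semola \cite{BMS}. The outcome is a measurable flow $\Phi_t$ on $SX$ which preserves $\mu.$

\begin{quest}\label{main question} Do these two geodesic flows coincide? In other words, do waves of high frequency follow geodesics, although the singular points which diffract them can be dense?
\end{quest}

Our main result answers Question \ref{main question} with no assumption on the singularities.

\begin{thm}\label{egorov} Let $X$ be a compact Alexandrov space without boundary. For every $t\in\mathbb{R},$ we have $\alpha_t(\Pi_X)=\Pi_X$ and
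\[\sym\big(e^{it\Lambda}Te^{-it\Lambda}\big)=\sym(T)\circ\Phi_t,\quad T\in\Pi_X.\]
\end{thm}

As a consequence, the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Shn,Zel87,CdV} holds on these spaces. An orthonormal eigenbasis $(e_k)_{k\geq0}$ is always ordered by increasing eigenvalue. We call it \textit{equidistributed} if the measures $|e_k|^2m$ converge weakly to the normalised volume along a subsequence of density one.

\begin{cor}\label{qe} Let $X$ be a compact Alexandrov space without boundary whose geodesic flow is ergodic. For every orthonormal eigenbasis of $\Lambda$ and every $T\in\Pi_X,$
\[\lim_{N\to\infty}\frac1N\sum_{k<N}\Big|\langle Te_k,e_k\rangle-\int_{SX}\sym(T)\,d\mu\Big|^2=0.\]
In particular, every orthonormal eigenbasis is equidistributed.
\end{cor}

\begin{cor}\label{convex} Let $\Omega\subset\mathbb{R}^n$ be a bounded convex domain.
\begin{enumerate}
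\item\label{convexa} If the billiard flow in $\Omega$ is ergodic, then every orthonormal basis of Dirichlet eigenfunctions, or of Neumann eigenfunctions, is equidistributed.
\item\label{convexb} For $n=2,$ this conclusion holds on a dense $G_{\delta}$ set of bounded convex domains (with respect to the Hausdorff metric).
\end{enumerate}
\end{cor}

A generic convex domain is strictly convex and has $C^1$ boundary \cite{Klee}. In contrast, the billiard in a smooth planar domain with positively curved boundary is never ergodic \cite{Laz}.

Let us relate these results to the literature. Weyl's law is known for measurable coefficients \cite{BS,BNR} and for a class of metric measure spaces containing Alexandrov spaces \cite{AHT,ZZ-Weyl}. Those methods cover the case $T=M_f$ of Theorem \ref{ctt}. Our proof of Theorems \ref{symbol thm} and \ref{ctt} is a microlocal form of the blow-up argument in \cite{AHT}. The recent extensions of Connes Trace Theorem in \cite{McD,Ponge} concern smooth manifolds.

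Quantum ergodicity is known for convex domains with $W^{2,\infty}$ boundary \cite{GeLe}, for piecewise smooth billiards \cite{ZeZw} and for orbifolds \cite{Kor}. For $C^1$ metrics, semiclassical measures propagate along bicharacteristics, which need not be unique \cite{BDL}. For Schr\"odinger operators whose potential has a gradient of bounded variation, the classical limit for averaged data is obtained in \cite{AFFGP} from uniqueness for the Liouville equation. These methods do not apply here. In the distance charts of an Alexandrov space, the metric tensor itself is only of bounded variation, so that the Christoffel symbols are measures. Some geometric hypothesis is needed in Theorem \ref{egorov}, because rays split at a jump of the metric \cite{JSS}.

The proof of Theorem \ref{egorov} uses neither a parametrix nor the geodesic equation. We show that, modulo $\mathcal{N}_X,$ certain functions of the distance stay semiconcave along $\alpha_t.$ For curves, this is the defining property of the quasigeodesics of \cite{PP}, and we borrow from there the idea that a quasigeodesic tangent to a shortest path must follow it. The obstacle is an interference term, carried by the cut locus, which has no sign. We remove it by proving that averages of distance functions have absolutely continuous Laplacian.

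Theorem \ref{egorov} is a statement in the mean square over the spectrum and says nothing about an individual wave packet. Our proof needs the bound on sectional curvature. We do not know whether a lower Ricci bound would suffice.

The paper is organised as follows. Section \ref{prelim} lists the results which we use. Theorems \ref{symbol thm} and \ref{ctt} are proved in Section \ref{symbol section}. Section \ref{distance section} treats averages of distance functions and Section \ref{virial section} contains the semiconcavity estimate for waves. Theorem \ref{egorov} is proved in Section \ref{egorov section} and its corollaries in Section \ref{qe section}.

\section{Preliminaries and notations}\label{prelim}

We write $\Lambda e_k=\lambda_ke_k$ and $d_y=d(y,\cdot).$ Functions on $X$ are identified with their pull-backs to $SX.$ The metric on tangent vectors is extended bilinearly to complex vectors. The operator $R=\nabla\Lambda^{-1}:L_2(X)\to L_2(TX)$ is isometric on the orthogonal complement of the constants. If $V_1,\dots,V_n$ is a measurable orthonormal frame, then
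\begin{equation}\label{frame}
R^{\ast}M_fR=\sum_{j=1}^nR_{V_j}^{\ast}M_fR_{V_j}\in\mathcal{P},\quad f\in L_{\infty}(X).
\end{equation}

\subsection{Traces on $\mathcal{L}_{1,\infty}$}

The ideal $\mathcal{L}_{1,\infty}$ consists of the compact operators with singular values $O(1/k).$ Define $A_0$ by $A_0e_k=(k+1)^{-1}e_k.$ A trace $\varphi$ on $\mathcal{L}_{1,\infty}$ is normalised if $\varphi(A_0)=1.$ A continuous trace vanishes on operators with singular values $o(1/k).$ The next fact is a case of the results on modulated operators in \cite{KLPS}.

\begin{fact}\label{klps} If $B$ is bounded and the sums $\sum_{k\leq N}\langle BA_0e_k,e_k\rangle$ are bounded in $N,$ then every trace on $\mathcal{L}_{1,\infty}$ vanishes on $BA_0.$
\end{fact}

\subsection{Charts and heat kernel}

For type (A), we refer to \cite{BGP,OS,KMS}. For both types, the heat kernel estimates follow from Ahlfors regularity and the Poincar\'e inequality \cite{Sturm}.

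\begin{fact}\label{charts} An open subset of full measure in $X$ is covered by countably many bi-Lipschitz charts. In each of them, the gradient and the measure $m$ are those of a bounded, uniformly positive, measurable metric tensor $g.$ Lipschitz functions are dense in the form domain $W^{1,2}(X).$ The heat kernel satisfies, for some $\varkappa>0$ and all $0<t\leq1,$
\begin{equation}\label{heat}
\|p_t(x,\cdot)\|_{L_2}\leq Ct^{-\frac n4},\quad \|p_t(x,\cdot)-p_t(y,\cdot)\|_{L_2}\leq Ct^{-\frac n4}\Big(\frac{d(x,y)}{\sqrt t}\Big)^{\varkappa}.
\end{equation}
\end{fact}

\subsection{Comparison geometry}

In the rest of this section, $X$ is of type (A). After rescaling, its curvature is at least $-1.$ A \textit{geodesic} is a locally minimising curve of unit speed. It is \textit{minimal} if it realises the distance between its ends.

We use the following standard facts \cite{BGP,BBI}. Geodesics do not branch and are determined by their initial directions. Adjacent angles at an interior point of a geodesic add up to $\pi.$ If minimal geodesics of lengths $a$ and $b$ leave a point at the angle $\vartheta,$ then the distance $\ell$ between their ends satisfies the hinge inequality
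\begin{equation}\label{hinge}
\cosh\ell\leq\cosh a\cosh b-\sinh a\sinh b\cos\vartheta.
\end{equation}
Along a minimal geodesic, the function $F=\cosh d_y$ satisfies $F''\leq F$ in the sense of distributions.

A Lipschitz function $f$ is differentiable at almost every $x.$ At such a point, its derivative along a geodesic with initial direction $\xi\in S_xX$ equals
\[v_f(\xi)=\langle\nabla f(x),\xi\rangle.\]
We call $f$ \textit{$1$-concave} if $f(\gamma(s))-s^2/2$ is concave for every minimal geodesic $\gamma.$

\subsection{Geodesic flow}

\begin{thm}[\cite{KLP,BMS}]\label{flow} If $X$ has no boundary, then $\mu$-almost every $\xi\in SX$ is the velocity at time $0$ of a geodesic $\gamma_{\xi}:\mathbb{R}\to X.$ The flow $\Phi_t\xi=\gamma_{\xi}'(t)$ preserves $\mu.$
\end{thm}

\subsection{Laplacian of the distance function}

For a Lipschitz function $f$ and a measure $\sigma,$ the equality $\Delta f=\sigma$ means that $\int\langle\nabla f,\nabla\chi\rangle dm=-\int\chi\,d\sigma$ for Lipschitz test functions $\chi.$ A \textit{ray} from $y$ is a minimal geodesic starting at $y$ which has no minimal extension beyond its end.

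The space $(X,d,m)$ satisfies the curvature-dimension condition $\mathrm{CD}(-(n-1),n)$ by \cite{Pet,ZZ}. Hence, the formula of Cavalletti and Mondino applies to it.

\begin{thm}[\cite{CM}]\label{cm} For every $y\in X,$ there is a disintegration $m=\int m_r\,dq(r)$ over the rays $r$ from $y,$ where $m_r$ is a non-atomic probability measure on $r.$ On $X\setminus\{y\},$ $\Delta d_y$ is a Radon measure of the form
\[\Delta d_y=w\,m-\int h(r)\,\delta_{\mathrm{end}(r)}\,dq(r),\]
where $h\geq0$ and $w$ is a locally integrable function with $w\leq(n-1)\coth d_y.$
\end{thm}

\subsection{Bochner inequality}

Let $f$ be Lipschitz and $1$-concave and let $s\geq0.$ Set $m_s=e^{sf}m$ and $K=-(n-1)-s.$ By the stability of the condition $\mathrm{RCD}$ under semiconvex weights \cite{AGS}, the space $(X,d,m_s)$ is $\mathrm{RCD}(K,\infty).$ Its Laplacian is $L=\Delta+s\langle\nabla f,\nabla\cdot\rangle,$ with the same domain as $\Delta.$ We need the following consequences \cite{AGS,Savare,Gigli}.

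\begin{fact}\label{rcd} In the above setting, the following holds.
\begin{enumerate}
\item\label{rcda} For $0<t\leq1,$ we have
\[\|\nabla e^{tL}u\|_{L_{\infty}}\leq e^{-Kt}\|\nabla u\|_{L_{\infty}},\quad \|\nabla e^{tL}u\|_{L_{\infty}}\leq Ct^{-\frac12}\|u\|_{L_{\infty}}.\]
\item\label{rcdb} Let $u\in\mathrm{dom}(L)$ be real and Lipschitz, with $Lu\in W^{1,2}.$ Then $|\nabla u|^2\in W^{1,2},$ with a norm bounded in terms of $\|\nabla u\|_{L_{\infty}}$ and $\|Lu\|_{L_2}.$ For every Lipschitz $\chi\geq0,$
\[-\frac12\int\langle\nabla|\nabla u|^2,\nabla\chi\rangle dm_s-\int\chi\langle\nabla u,\nabla Lu\rangle dm_s\geq K\int\chi|\nabla u|^2dm_s.\]
\end{enumerate}
\end{fact}

In particular, the eigenfunctions of $\Delta$ are Lipschitz.

\section{Principal symbol and Connes Trace Theorem}\label{symbol section}

In this section, $X$ is of type (A) or (L). The only geometric input is Fact \ref{charts}.

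\subsection{Blow-up of operators}

Assign a chart to almost every point of $X$ in a measurable way. Let $x$ be a Lebesgue point of $g$ in its chart. After an affine change of coordinates, $x=0$ and $g(x)=1.$ This identifies $T_xX$ with $\mathbb{R}^n.$

\begin{nota} For $h>0$ and $w\in L_2(\mathbb{R}^n,\mathbb{C}^{1+n}),$ let $J_hw\in L_2(X)\oplus L_2(TX)$ be equal to $h^{-n/2}w(\cdot/h)$ in the chart and to $0$ outside. We use the same notation for the scalar and the vector parts separately. We write $u_h\approx u_h'$ if $\|u_h-u_h'\|_{L_2}\to0$ as $h\to0.$
\end{nota}

The operators $J_h$ are uniformly bounded. If $x$ is a Lebesgue point of a bounded function $f,$ then
\begin{equation}\label{lebesgue}
fJ_hw\approx f(x)J_hw.
\end{equation}
Indeed, this is clear for $w\in C_c,$ and the general case follows by density. In particular, $\|J_hw\|\to\|w\|.$

Consider the self-adjoint operator $\mathcal{D}(u,V)=(\nabla^{\ast}V,\nabla u)$ on $L_2(X)\oplus L_2(TX).$ Let $\mathcal{D}_0$ be its counterpart on $\mathbb{R}^n.$

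\begin{lem}\label{blowup} Let $\phi$ be a bounded function on $\mathbb{R}$ with finitely many discontinuities. For every $w\in L_2(\mathbb{R}^n,\mathbb{C}^{1+n}),$ we have $\phi(h\mathcal{D})J_hw\approx J_h\phi(\mathcal{D}_0)w.$
\end{lem}
\begin{proof} For $w=(u,V)\in C_c^{\infty}$ and small $h,$ set $w_h=(J_hu,(\det g)^{-1/2}J_hV).$ Integration by parts in the chart shows that $w_h\in\mathrm{dom}(\mathcal{D})$ and
\[h\mathcal{D}w_h=\big(-(\det g)^{-\frac12}J_h\,\mathrm{div}V,\ g^{-1}J_h\nabla u\big).\]
By \eqref{lebesgue}, $w_h\approx J_hw$ and $h\mathcal{D}w_h\approx J_h\mathcal{D}_0w.$ Hence,
\[(h\mathcal{D}\pm i)^{-1}J_h(\mathcal{D}_0\pm i)w\approx J_hw.\]
Since $C_c^{\infty}$ is a core for $\mathcal{D}_0,$ the assertion holds for $\phi(s)=(s\pm i)^{-1}.$ By the Stone-Weierstrass theorem, it holds for every $\phi\in C_0(\mathbb{R}).$

Let $\phi$ be arbitrary and let $\chi\in C_c(\mathbb{R})$ vanish near its discontinuities. Applying the preceding paragraph to $\chi$ and to $\phi\chi,$ we obtain the assertion for $w$ in the range of $\chi(\mathcal{D}_0).$ The operator $\mathcal{D}_0$ has no eigenvalue other than $0,$ so the assertion follows for all $w\perp\ker(\mathcal{D}_0).$ Finally, the elements $w=(0,V)$ with $V\in C_c^{\infty}$ and $\mathrm{div}V=0$ are dense in $\ker(\mathcal{D}_0).$ For them, $\mathcal{D}w_h=0$ and $\phi(h\mathcal{D})w_h=\phi(0)w_h.$
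\end{proof}

\begin{defi} A bounded family $(T_h)_{h>0}$ in $B(L_2(X))$ has symbol $b\in L_{\infty}(TX)$ if, for almost every $x$ and for all $w\in L_2(\mathbb{R}^n),$
\[T_hJ_hw\approx J_h\,b(x,-i\nabla)w,\quad T_h^{\ast}J_hw\approx J_h\,\bar{b}(x,-i\nabla)w.\]
Here, $b(x,-i\nabla)$ is the Fourier multiplier on $T_xX=\mathbb{R}^n$ given by $b(x,\cdot).$
\end{defi}

Symbols respect sums, products and adjoints. The off-diagonal entries of $\mathrm{sgn}(h\mathcal{D})$ are $R$ and $R^{\ast},$ and the first diagonal entry of $|\mathcal{D}|$ is $\Lambda.$ By Lemma \ref{blowup} and \eqref{lebesgue}, the families $M_f,$ $R_V$ and $\phi(h\Lambda)$ have symbols $f(x),$ $\langle V(x),\xi\rangle/|\xi|$ and $\phi(|\xi|),$ respectively.

\begin{lem}\label{hs} If $(T_h)$ has symbol $b,$ then
\[\lim_{h\to0}h^n\|T_hE_{1/h}\|_{\HS}^2=(2\pi)^{-n}\int_X\int_{|\xi|\leq1}|b(x,\xi)|^2\,d\xi\,dm(x).\]
\end{lem}
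\begin{proof} Let $G$ be the Euclidean heat kernel at time $1.$ We claim that
\begin{equation}\label{gauss}
h^{\frac n2}p_{h^2}(x,\cdot)\approx J_hG.
\end{equation}
Let $0\leq\beta_{\epsilon}\in C_c(\mathbb{R}^n)$ have integral $1$ and support in the ball of radius $\epsilon.$ The function $h^{-n/2}J_h\beta_{\epsilon}$ is supported within the distance $C\epsilon h$ from $x,$ and its integral tends to $1.$ By \eqref{heat},
\[\limsup_{h\to0}\|h^{\frac n2}p_{h^2}(x,\cdot)-e^{h^2\Delta}J_h\beta_{\epsilon}\|_{L_2}\leq C\epsilon^{\varkappa}.\]
By Lemma \ref{blowup}, $e^{h^2\Delta}J_h\beta_{\epsilon}\approx J_h(G\ast\beta_{\epsilon}).$ Letting $\epsilon\to0,$ we obtain \eqref{gauss}.

It follows from \eqref{gauss}, \eqref{heat} and dominated convergence that
\[h^n\|T_he^{h^2\Delta}\|_{\HS}^2=\int_X\|T_hh^{\frac n2}p_{h^2}(x,\cdot)\|_{L_2}^2dm(x)\to(2\pi)^{-n}\int_{TX}|b|^2e^{-2|\xi|^2}d\xi\,dm.\]
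It remains to replace $T_h$ with $T_h\phi(h\Lambda),$ where $\phi(s)=e^{s^2}$ on $(0,1]$ and $\phi=0$ elsewhere.
\end{proof}

The case $T_h=1$ is Weyl's law
\begin{equation}\label{weyl}
N(\lambda)\sim C_X\lambda^n,\quad C_X=(2\pi)^{-n}\omega_nm(X).
\end{equation}
The symbol of a constant family $T\in\mathcal{P}$ is homogeneous of degree $0.$ Let $\sym(T)$ be the corresponding function on $SX.$ By Lemma \ref{hs},
\begin{equation}\label{isometry}
\lim_{\lambda\to\infty}N(\lambda)^{-1}\|TE_{\lambda}\|_{\HS}^2=\int_{SX}|\sym(T)|^2d\mu.
\end{equation}
In particular, $\sym$ is a well-defined $\ast$-homomorphism on $\mathcal{P}.$ Its range consists of the polynomials in $\xi$ with bounded measurable coefficients and is dense in $L_2(SX).$

\subsection{Proof of Theorem \ref{symbol thm}}

Let $\mathfrak{B}$ be the set of all bounded operators $T$ such that $\|[T,E_{\lambda}]\|_{\HS}^2=o(N(\lambda)).$ This algebra is familiar from Szeg\H{o} limit theorems (see e.g. \cite{Bedos}).

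\begin{lem}\label{folner} The set $\mathfrak{B}$ is a $C^{\ast}$-algebra which contains $\Pi_X.$ For $S,T\in\mathfrak{B},$ we have $\|T^{\ast}\|_{\ast}=\|T\|_{\ast}$ and
\begin{equation}\label{module}
\|ST\|_{\ast}\leq\|S\|\|T\|_{\ast},\quad \|ST\|_{\ast}\leq\|S\|_{\ast}\|T\|,
\end{equation}
\begin{equation}\label{tracial}
\Tr(E_{\lambda}STE_{\lambda})=\Tr(E_{\lambda}SE_{\lambda}\cdot E_{\lambda}TE_{\lambda})+o(N(\lambda)).
\end{equation}
\end{lem}
\begin{proof} By the Leibniz rule, $\mathfrak{B}$ is a $\ast$-algebra. Lemma \ref{hs}, applied to $(1-E_{1/h})T$ and to $(1-E_{1/h})T^{\ast},$ shows that $\mathcal{P}\subset\mathfrak{B}.$ The inequality
\[\|[T,E_{\lambda}]\|_{\HS}\leq\|TE_{\lambda}\|_{\HS}+\|T^{\ast}E_{\lambda}\|_{\HS}\]
shows that $\mathfrak{B}$ is norm closed and contains $\Pi_X.$ For $T\in\mathfrak{B},$ both $TE_{\lambda}$ and $E_{\lambda}T$ differ from $E_{\lambda}TE_{\lambda}$ by $o(N(\lambda)^{1/2})$ in the Hilbert-Schmidt norm. This yields the remaining assertions.
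\end{proof}

\begin{proof}[Proof of Theorem \ref{symbol thm}] By Lemma \ref{folner}, $\Pi_X$ is the closure of $\mathcal{P}$ in $\mathfrak{B}$ with respect to $\|\cdot\|_{\ast}.$ It is norm closed, and $\sym$ extends uniquely to a $\ast$-linear mapping $\Pi_X\to L_2(SX)$ satisfying \eqref{isometry}. The kernel of this mapping is $\mathcal{N}_X.$ Approximating one factor at a time and using \eqref{module}, we see that $\Pi_X$ is an algebra and that $\sym$ is multiplicative. For $T\in\Pi_X$ and $S\in\mathcal{P},$
\[\|\sym(T)\sym(S)\|_{L_2}=\|TS\|_{\ast}\leq\|T\|\|\sym(S)\|_{L_2}.\]
Hence, $\sym(T)\in L_{\infty}(SX).$

It remains to prove surjectivity. Let $a\in L_{\infty}(SX)$ and $-1\leq a\leq1.$ By density and continuous functional calculus, there are self-adjoint contractions $S_k\in\Pi_X$ with $\|\sym(S_k)-a\|_{L_2}\leq2^{-k}.$ Choose $\ell_k\uparrow\infty$ so that $N(\ell_{k-1})\leq4^{-k}N(\ell_k)$ and so that, for all $\lambda\geq\ell_k$ and $j\leq k,$
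\[\|[S_k,E_{\lambda}]\|_{\HS}\leq2^{-k}N(\lambda)^{\frac12},\quad \|(S_k-S_j)E_{\lambda}\|_{\HS}\leq2^{2-j}N(\lambda)^{\frac12}.\]
Set $P_k=E_{\ell_{k+1}}-E_{\ell_k}$ and $T=\sum_kP_kS_kP_k.$ This is a self-adjoint contraction.

Let $k>j$ and $\ell_k\leq\lambda<\ell_{k+1},$ so that $E_{\lambda}=E_{\ell_{k-1}}+P_{k-1}E_{\lambda}+P_kE_{\lambda}.$ We have $\|(T-S_j)E_{\ell_{k-1}}\|_{\HS}\leq2^{1-k}N(\lambda)^{1/2}.$ For $i\in\{k-1,k\},$ we have
\[\|(T-S_j)P_iE_{\lambda}\|_{\HS}\leq\|[S_i,P_iE_{\lambda}]\|_{\HS}+\|(S_i-S_j)E_{\lambda}\|_{\HS}\leq(2^{1-i}+2^{2-j})N(\lambda)^{\frac12}.\]
Thus, $\|T-S_j\|_{\ast}\leq2^{3-j}$ for every $j.$ Therefore, $T\in\Pi_X$ and $\sym(T)=a.$
\end{proof}

\subsection{Proof of Theorem \ref{ctt}}

\begin{proof} Polarising \eqref{isometry}, we obtain
\begin{equation}\label{local weyl}
\lim_{\lambda\to\infty}N(\lambda)^{-1}\Tr(E_{\lambda}TE_{\lambda})=\int_{SX}\sym(T)\,d\mu,\quad T\in\Pi_X.
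\end{equation}
Denote the right hand side by $c.$ By \eqref{weyl}, the multiplicity of $\lambda_k$ is $o(k).$ Hence,
\[s_k=\frac1{k+1}\sum_{j=0}^k(\langle Te_j,e_j\rangle-c)\to0.\]
Set $s_{-1}=0$ and define $Z$ by $Ze_k=s_{k-1}e_k.$ We have
\[\langle(T-c-Z)A_0e_k,e_k\rangle=s_k-s_{k-1}.\]
By Fact \ref{klps}, $\varphi((T-c-Z)A_0)=0.$ The singular values of $ZA_0$ are $o(1/k),$ so $\varphi(TA_0)=c.$ By \eqref{weyl}, the singular values of $(1-\Delta)^{-n/2}-C_XA_0$ are also $o(1/k).$ This completes the proof.
\end{proof}

\section{Averages of distance functions}\label{distance section}

In Sections \ref{distance section}--\ref{egorov section}, $X$ is a compact Alexandrov space without boundary, of curvature at least $-1.$

The singular part of $\Delta d_y$ lives on the ends of the rays from $y.$ We show that it disappears after averaging in $y.$ The reason is that the end of a ray moves with positive speed when $y$ moves along the ray. For a geodesic $\gamma:\mathbb{R}\to X,$ set
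\[c_{\gamma}(t)=\max\{s\geq t:\ \gamma|_{[t,s]}\mbox{ is minimal}\}.\]
This function is finite and non-decreasing, and $c_{\gamma}(t)>t.$

\begin{lem}\label{cut} For every $t\in\mathbb{R},$ there is $\kappa>0$ such that $c_{\gamma}(t+\eta)\geq c_{\gamma}(t)+\kappa\eta$ for all small $\eta>0.$ Consequently, the preimage under $c_{\gamma}$ of a null set is a null set.
\end{lem}
\begin{proof} Let $t=0$ and $b=c_{\gamma}(0).$ Choose $0<\rho\leq b/4$ such that $\gamma$ is minimal on $[b-2\rho,b+2\rho].$ The positive constants $c,C$ below depend only on $\rho$ and on the diameter of $X.$

Let $0<\eta\leq\rho/2$ and $0<\kappa\leq1.$ Suppose that $\gamma$ is not minimal on $[\eta,b+\kappa\eta].$ Then there is a minimal geodesic $\beta:[\eta,b']\to X$ from $\gamma(\eta)$ to $\gamma(b+\kappa\eta)$ with $b-\kappa\eta\leq b'<b+\kappa\eta.$ Let $\vartheta$ be the angle between $\beta$ and $\gamma|_{[\eta,b]}$ at $\gamma(\eta).$ Set
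\[z=\beta(b-\rho),\quad D(s)=d(z,\gamma(b+s)).\]
By construction,
\begin{equation}\label{cut1}
D(\kappa\eta)<\rho+\kappa\eta.
\end{equation}

The hinge formed by $\gamma|_{[0,\eta]}$ and $\beta|_{[\eta,b-\rho]}$ has the angle $\pi-\vartheta$ and the sides $\eta$ and $b-\rho-\eta\geq2\rho.$ By \eqref{hinge}, $d(\gamma(0),z)\leq b-\rho-c\eta\vartheta^2.$ Since $\gamma$ is minimal on $[0,b],$ it follows that
\begin{equation}\label{cut2}
D(0)\geq\rho+c\eta\vartheta^2.
\end{equation}

Next, \eqref{hinge} yields $\ell=d(z,\gamma(b-\rho))\leq C\vartheta.$ A minimal geodesic from $\gamma(b-\rho)$ to $z$ makes angles $\vartheta_1$ and $\pi-\vartheta_1$ with the two directions of $\gamma.$ Again by \eqref{hinge},
\[D(0)\leq\rho-\ell\cos\vartheta_1+C\ell^2,\quad D(-2\rho)\leq\rho+\ell\cos\vartheta_1+C\ell^2.\]
By the choice of $\rho,$ we have $D(-2\rho)+D(2\rho)\geq4\rho.$ Therefore,
\[D(2\rho)\geq D(0)+2\rho-C\vartheta^2.\]
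The function $F=\cosh D$ satisfies $F''\leq F$ on $[0,2\rho].$ Hence,
\[F(s)\geq\frac{\sinh(2\rho-s)F(0)+\sinh(s)F(2\rho)}{\sinh(2\rho)}\geq\cosh(D(0)+s)-Cs\vartheta^2.\]
For $s\leq\rho/2,$ we have $D(s)\geq\rho/2$ by \eqref{cut2}, and so $D(s)\geq D(0)+s-Cs\vartheta^2.$ Together with \eqref{cut2}, this gives
\[D(\kappa\eta)\geq\rho+\kappa\eta+(c-C\kappa)\eta\vartheta^2.\]
If $\kappa\leq c/C,$ this contradicts \eqref{cut1}. The first assertion is proved.

It follows that $c_{\gamma}'>0$ almost everywhere. Since $c_{\gamma}$ is monotone, the integral of $c_{\gamma}'$ over the preimage of a Borel set does not exceed the measure of that set. This proves the second assertion.
\end{proof}

\begin{lem}\label{ends} Let $Y\subset X$ be a Borel set with $m(Y)=0.$ For almost every $y\in X,$ the rays from $y$ which end in $Y$ form a $q$-null set, where $q$ is as in Theorem \ref{cm}.
\end{lem}
\begin{proof} Call a pair $(\xi,\ell)\in SX\times(0,\infty)$ \textit{good} if $\gamma=\gamma_{\xi}$ is defined on $\mathbb{R}$ and $\gamma(c_{\gamma}(-\ell))\notin Y.$ By Theorem \ref{flow} and the Fubini theorem, the set $\{s:\gamma_{\xi}(s)\in Y\}$ is null for almost every $\xi.$ By Lemma \ref{cut}, almost every pair is good.

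Fix a point $z$ with Euclidean tangent space such that almost every pair in $S_zX\times(0,\infty)$ is good. Consider the pairs for which there is a minimal geodesic of length $\ell$ leaving $z$ in the direction $-\xi.$ By \eqref{hinge}, the end of this geodesic is a Lipschitz function of $\ell\xi\in\mathbb{R}^n.$ Lipschitz mappings send null sets to $m$-null sets. Hence, for almost every $y,$ each minimal geodesic from $y$ to $z$ equals $\gamma_{\xi}|_{[-\ell,0]}$ for a good pair $(\xi,\ell).$ Since geodesics do not branch, the ray which extends it is $\gamma_{\xi}$ restricted to $[-\ell,c_{\gamma_{\xi}}(-\ell)].$ This ray does not end in $Y.$

The set of all $(y,z)$ such that $z$ lies on a ray from $y$ ending in $Y$ is analytic, hence measurable. We have shown that it is null. So, for almost every $y,$ the union of the rays from $y$ ending in $Y$ is $m$-null. The assertion follows from the disintegration of $m.$
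\end{proof}

\begin{nota}\label{theta} For $\delta>0,$ define $\theta:[0,\infty)\to[0,\infty)$ by
\[\theta(0)=0,\quad \theta'(s)=\min\{(s-\delta)_+,\tanh\delta\}.\]
For $y\in X,$ set $f_y=\theta\circ d_y.$
\end{nota}

Note that $\theta$ vanishes exactly on $[0,\delta]$ and that
\begin{equation}\label{parabola}
\theta(\delta+s)=\frac{s^2}{2},\quad 0\leq s\leq\tanh\delta.
\end{equation}

\begin{lem}\label{average} Every $f_y$ is $1$-Lipschitz and $1$-concave. If $B\subset X$ is a ball, then
\[f=\frac1{m(B)}\int_Bf_y\,dm(y)\]
is $1$-Lipschitz and $1$-concave, and $\Delta f\in L_1(X).$
\end{lem}
\begin{proof} Let $\gamma$ be a minimal geodesic with an interior point $\gamma(s_0)\neq y.$ By \eqref{hinge}, $d_y(\gamma(s))\leq r(s),$ with equality at $s_0,$ where $r$ is the distance from a fixed point along a line in the hyperbolic plane. We have $\theta''\leq1$ and $\theta'\coth\leq1.$ Therefore,
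\[(\theta\circ r)''=\theta''(r)(r')^2+\theta'(r)\coth(r)(1-(r')^2)\leq1.\]
Since $\theta$ is non-decreasing and vanishes near $0,$ it follows that $f_y$ is $1$-concave. Clearly, it is $1$-Lipschitz. Both properties pass to $f.$

By Theorem \ref{cm} and the chain rule, $\sigma_y=\Delta f_y=\theta'(d_y)\Delta d_y+\theta''(d_y)m$ is a measure with $\sigma_y\leq nm.$ Since $\sigma_y(X)=0,$ its total variation is at most $2nm(X).$ The mapping $y\to\sigma_y$ is weakly continuous, and $\Delta f$ is the average of $\sigma_y$ over $B.$ Let $Y$ be a Borel set with $m(Y)=0.$ By Theorem \ref{cm} and Lemma \ref{ends}, $\sigma_y(Y)=0$ for almost every $y.$ Hence, the finite measure $\Delta f$ is absolutely continuous.
\end{proof}

\section{Semiconcave functions along waves}\label{virial section}

The next lemma is a one-sided Rellich identity. The device of reading a Hessian bound from the Bochner inequality with a large weight appears in \cite{Ketterer}.

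\begin{lem}\label{rellich} Let $f$ be Lipschitz and $1$-concave. If $u$ is a finite linear combination of eigenfunctions, then
\[-\Re\int\langle\nabla f,\nabla u\rangle\Delta\bar{u}\,dm\leq\int|\nabla u|^2dm+\frac12\int\langle\nabla f,\nabla|\nabla u|^2\rangle dm.\]
\end{lem}
\begin{proof} We may assume that $u$ is real. Fix $s>0$ and apply Fact \ref{rcd} \eqref{rcdb} to $u_{\epsilon}=e^{\epsilon L}u$ and $\chi=e^{-sf}.$ Integrating the second term by parts, we obtain
\[\frac s2\int\langle\nabla|\nabla u_{\epsilon}|^2,\nabla f\rangle dm+\int Lu_{\epsilon}\big(Lu_{\epsilon}-s\langle\nabla f,\nabla u_{\epsilon}\rangle\big)dm\geq K\int|\nabla u_{\epsilon}|^2dm.\]
As $\epsilon\to0,$ the functions $u_{\epsilon}$ are uniformly Lipschitz and converge to $u$ in the graph norm of $L.$ Hence, $|\nabla u_{\epsilon}|^2$ is bounded in $W^{1,2}$ and converges weakly there to $|\nabla u|^2.$ In the limit,
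\[\frac s2\int\langle\nabla|\nabla u|^2,\nabla f\rangle dm+\int\big(\Delta u+s\langle\nabla f,\nabla u\rangle\big)\Delta u\,dm\geq-(n-1+s)\int|\nabla u|^2dm.\]
Divide by $s$ and let $s\to\infty.$
\end{proof}

\begin{nota} For $f\in L_{\infty}(X),$ $b\in L_1(X)$ and $\psi$ in the range of some $E_{\lambda},$ set
\[Q_f=\frac12(M_f+R^{\ast}M_fR),\quad I_b(\psi)=\int b\,(|\psi|^2-|R\psi|^2)\,dm.\]
\end{nota}

By \eqref{frame}, we have $Q_f\in\mathcal{P}$ and $\sym(Q_f)=f.$

\begin{lem}\label{wave} Let $f$ be real and Lipschitz and let $\psi$ be a unit vector in the range of $E_{\lambda}.$ Set $\psi(t)=e^{-it\Lambda}\psi$ and $F(t)=\langle\alpha_t(Q_f)\psi,\psi\rangle.$ We have
\[F'(t)=\Re\langle R_{\nabla f}\psi(t),\psi(t)\rangle.\]
If, in addition, $f$ is $1$-concave and $\Delta f\in L_1(X),$ then
\[F''(t)\leq1+\frac12I_{\Delta f}(\psi(t)).\]
\end{lem}
\begin{proof} The function $u=\Lambda^{-1}\psi(t)$ satisfies $\ddot{u}=\Delta u,$ $\dot{u}=-i\psi(t)$ and $\nabla u=R\psi(t).$ Thus,
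\[F=\frac12\int f\,(|\dot{u}|^2+|\nabla u|^2)\,dm.\]
Differentiating and integrating by parts, we obtain
\[F'=-\Re\int\overline{\dot{u}}\,\langle\nabla f,\nabla u\rangle dm,\]
which is the first assertion. Differentiating again and using Lemma \ref{rellich}, we obtain
\begin{align*}
F''&=-\Re\int\langle\nabla f,\nabla u\rangle\Delta\bar{u}\,dm-\frac12\int\langle\nabla f,\nabla|\dot{u}|^2\rangle dm\\
&\leq1-\frac12\int\big\langle\nabla f,\nabla(|\dot{u}|^2-|\nabla u|^2)\big\rangle dm.
\end{align*}
The function $|\dot{u}|^2-|\nabla u|^2$ belongs to $W^{1,2}\cap L_{\infty}.$ It is the limit, in $W^{1,2}$ and almost everywhere, of a uniformly bounded sequence of Lipschitz functions. Since $\Delta f\in L_1(X),$ we may integrate by parts once more.
\end{proof}

The next lemma removes the interference term. This is the place where $\Delta f$ has to be a function rather than a measure.

\begin{lem}\label{interference} Let $b\in L_1(X).$ As $\lambda\to\infty,$ we have $\sum_j|I_b(\psi_j)|=o(N(\lambda))$ uniformly over all orthonormal bases $(\psi_j)$ of the range of $E_{\lambda}.$
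\end{lem}
\begin{proof} If $b$ is bounded, then $I_b(\psi)=\langle T\psi,\psi\rangle,$ where $T=M_b-R^{\ast}M_bR.$ By \eqref{frame}, $\sym(T)=0.$ Hence,
\[\sum_j|I_b(\psi_j)|\leq N(\lambda)^{\frac12}\|TE_{\lambda}\|_{\HS}=o(N(\lambda)).\]
Bounded functions are dense in $L_1(X).$ So, it suffices to show that, for $\lambda\geq1,$
\begin{equation}\label{pointwise}
\sum_j(|\psi_j|^2+|R\psi_j|^2)=\sum_{0<\lambda_k\leq\lambda}(|e_k|^2+\lambda_k^{-2}|\nabla e_k|^2)\leq C\lambda^n
\end{equation}
almost everywhere. By \eqref{heat} and Fact \ref{rcd} \eqref{rcda}, the norms of $e^{t\Delta}$ and $\nabla e^{t\Delta}$ from $L_2$ to $L_{\infty}$ are at most $Ct^{-n/4}$ and $Ct^{-n/4-1/2},$ respectively. Taking $t=\lambda^{-2},$ we obtain
\[\sum_{\lambda_k\leq\lambda}|e_k|^2\leq C\lambda^n,\quad \sum_{\lambda_k\leq\lambda}|\nabla e_k|^2\leq C\lambda^{n+2}.\]
Summation over dyadic intervals yields \eqref{pointwise}.
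\end{proof}

\section{Proof of Theorem \ref{egorov}}\label{egorov section}

Fix a sequence of values of $\lambda$ tending to infinity, and a free ultrafilter on it. For $T\in\mathfrak{B},$ let $\tau(T)$ be the limit of $N(\lambda)^{-1}\Tr(E_{\lambda}TE_{\lambda})$ along this ultrafilter. By \eqref{tracial}, $\tau$ is a tracial state on $\mathfrak{B}.$ Set $\|T\|_{\tau}=\tau(T^{\ast}T)^{1/2}$ and
\[\mathcal{M}=\mathfrak{B}/\{T:\ \|T\|_{\tau}=0\}.\]
Since $e^{it\Lambda}$ commutes with $E_{\lambda},$ the group $\alpha_t$ acts on the $C^{\ast}$-algebra $\mathcal{M}$ and preserves $\tau.$ By Theorem \ref{symbol thm}, the image of $\Pi_X$ in $\mathcal{M}$ can be identified with $L_{\infty}(SX).$ By \eqref{local weyl}, $\tau$ restricts on it to the integral with respect to $\mu.$

We prove that $\alpha_t(a)=a\circ\Phi_t$ in $\mathcal{M}$ for all $a\in L_{\infty}(SX).$ We treat first functions on $X,$ then velocities, and finally long times.

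\begin{lem}\label{inequalities} Let $t\geq0.$
\begin{enumerate}
\item\label{ineqa} If $f$ is a real Lipschitz function, then $\|\alpha_t(f)-f\|_{\mathcal{M}}\leq t\|\nabla f\|_{L_{\infty}}.$
\item\label{ineqb} If $f=f_y$ is as in Notation \ref{theta} and $0\leq a\in L_{\infty}(SX),$ then
\[\tau(a\,\alpha_t(f))\leq\int_{SX}a\,\Big(f+tv_f+\frac{t^2}{2}\Big)d\mu.\]
\end{enumerate}
\end{lem}
\begin{proof} By Lemma \ref{wave}, the compression of $\alpha_t(Q_f)-Q_f$ to the orthogonal complement of the constants has norm at most $t\|\nabla f\|_{L_{\infty}}.$ Finite rank operators vanish in $\mathcal{M}.$ This proves \eqref{ineqa}.

To prove \eqref{ineqb}, first let $f$ be an average as in Lemma \ref{average}. Choose $0\leq A\in\Pi_X$ with $\sym(A)=a.$ Let $(\psi_j)$ be an orthonormal basis of the range of $E_{\lambda}$ such that $E_{\lambda}A\psi_j=r_j\psi_j,$ where $0\leq r_j\leq\|A\|.$ By Lemma \ref{wave} and the Taylor formula,
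\begin{align*}
\langle\alpha_t(Q_f)\psi_j,\psi_j\rangle\leq{}&\langle Q_f\psi_j,\psi_j\rangle+t\,\Re\langle R_{\nabla f}\psi_j,\psi_j\rangle+\frac{t^2}{2}\\
&+\frac12\int_0^t(t-s)I_{\Delta f}(e^{-is\Lambda}\psi_j)\,ds.
\end{align*}
Multiply by $r_j/N(\lambda)$ and sum over $j.$ For every $s,$ the vectors $e^{-is\Lambda}\psi_j$ form an orthonormal basis of the range of $E_{\lambda}.$ By Lemma \ref{interference}, the contribution of the integrals tends to $0.$ By \eqref{tracial}, the limit along the ultrafilter is the required inequality for $f.$

Now let the ball $B$ in Lemma \ref{average} shrink to $y.$ The averages converge to $f_y$ uniformly, and their gradients converge to $\nabla f_y$ weakly in $L_2.$ Hence, the inequality holds for $f_y.$
\end{proof}

\begin{nota} For $\delta>0,$ let $G_{\delta}$ be the set of all $\xi\in SX$ such that $\gamma_{\xi}$ is minimal on $[-2\delta,2\delta].$ Let $p_{\delta}\in L_{\infty}(SX)$ be its indicator function.
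\end{nota}

A geodesic is uniformly locally minimising on every compact interval. So, Theorem \ref{flow} implies that, for every $t\geq0,$
\begin{equation}\label{exhaust}
\lim_{\delta\to0}\mu\{\xi:\ \gamma_{\xi}\mbox{ is minimal on }[s-2\delta,s+2\delta]\mbox{ for all }s\in[0,t]\}=1.
\end{equation}

\begin{lem}\label{position} If $0\leq t<\tanh\delta$ and $f\in C(X),$ then $p_{\delta}\,\alpha_t(f)=p_{\delta}\,(f\circ\Phi_t).$
\end{lem}
\begin{proof} Since $\tau$ is a trace, we have $|\tau(a\,\alpha_t(f))|\leq\|a\|_{L_1}\|f\|_{L_{\infty}},$ and $\tau(a\,\alpha_t(f))\geq0$ for $a,f\geq0.$ Hence, there is a measurable family of probability measures $(\nu_{\xi})_{\xi\in SX}$ on $X$ such that
\begin{equation}\label{kernel}
\tau(a\,\alpha_t(f))=\int_{SX}a(\xi)\Big(\int_Xf\,d\nu_{\xi}\Big)d\mu(\xi),\quad a\in L_{\infty}(SX),\quad f\in C(X).
\end{equation}
Let $Y\subset X$ be countable and dense. For almost every $\xi\in SX,$ with base point $x,$ all the functions $f_y,$ $y\in Y,$ are differentiable at $x$ and, by Lemma \ref{inequalities},
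\begin{equation}\label{two}
\int d_y\,d\nu_{\xi}\leq d_y(x)+t,\quad \int f_y\,d\nu_{\xi}\leq f_y(x)+tv_{f_y}(\xi)+\frac{t^2}{2},\quad y\in Y.
\end{equation}

Fix such a vector $\xi\in G_{\delta}.$ We claim that $\nu_{\xi}$ is the point mass at $\gamma_{\xi}(t).$ Set $z=\gamma_{\xi}(\delta+t)$ and $s=\tanh\delta-t.$ Since $f_y$ is $1$-concave,
\[v_{f_y}(\xi)\leq\frac{f_y(x)-f_y(\gamma_{\xi}(-s))}{s}+\frac s2.\]
Let $y\in Y$ tend to $z.$ By \eqref{parabola}, we have $f_y(x)\to t^2/2$ and $f_y(\gamma_{\xi}(-s))\to(t+s)^2/2.$ So, the right hand side tends to $-t.$ The second inequality in \eqref{two} yields
\[\int f_z\,d\nu_{\xi}\leq\frac{t^2}{2}-t^2+\frac{t^2}{2}=0.\]
Thus, $d_z\leq\delta$ on the support of $\nu_{\xi}.$ Since $d(x,z)=\delta+t,$ we have $d_x\geq t$ on this support. Letting $y\to x$ in the first inequality in \eqref{two}, we conclude that $d_x=t$ there. Hence, every point of the support lies on a minimal geodesic from $x$ to $z,$ at the distance $t$ from $x.$ Such a geodesic is a minimal extension of $\gamma_{\xi}|_{[-\delta,0]},$ so it coincides with $\gamma_{\xi}.$ This proves the claim.

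Let $f$ be real and set $b=f\circ\Phi_t.$ By \eqref{kernel}, the claim and the trace property,
\[\|p_{\delta}(\alpha_t(f)-b)\|_{\tau}^2=\tau(p_{\delta}\,\alpha_t(f^2))-2\tau(p_{\delta}b\,\alpha_t(f))+\tau(p_{\delta}b^2)=0.\qedhere\]
\end{proof}

\begin{lem}\label{velocity} If $0\leq t<\tanh\delta$ and $a\in L_{\infty}(SX),$ then $p_{\delta}\,\alpha_t(a)=p_{\delta}\,(a\circ\Phi_t).$
\end{lem}
\begin{proof} Let $f$ be real and Lipschitz. For $s>0,$ set
\[A_s=\frac{\alpha_s(f)-f}{s}\in\mathcal{M},\quad a_s=\frac{f\circ\Phi_s-f}{s}\in L_{\infty}(SX).\]
Both families are bounded (the first one by Lemma \ref{inequalities}), and $a_s\to v_f$ almost everywhere as $s\to0.$ By Lemma \ref{position}, $p_{\epsilon}A_s=p_{\epsilon}a_s$ whenever $s<\tanh\epsilon.$ By \eqref{exhaust}, $\tau(p_{\epsilon})\to1$ as $\epsilon\to0.$ Hence, $\|A_s-v_f\|_{\tau}\to0.$

If $t+s<\tanh\delta,$ then Lemma \ref{position} also gives $p_{\delta}\,\alpha_t(A_s)=p_{\delta}\,(a_s\circ\Phi_t).$ Both $\alpha_t$ and composition with $\Phi_t$ preserve $\|\cdot\|_{\tau}.$ Letting $s\to0,$ we obtain the assertion for $a=v_f.$

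If the assertion holds for $a$ and $b,$ then
\[p_{\delta}\,\alpha_t(ab)=(a\circ\Phi_t)\,p_{\delta}\,\alpha_t(b)=p_{\delta}\,((ab)\circ\Phi_t).\]
So, it holds on the algebra generated by all $f$ and $v_f$ with Lipschitz $f.$ By Fact \ref{charts}, countably many of these real functions separate the points of a subset of full measure in $SX.$ Therefore, this algebra is dense in $L_2(SX).$ The assertion follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{egorov}] Fix $t>0$ and $\delta>0.$ Choose $l\in\mathbb{N}$ such that $s=t/l<\tanh\delta,$ and set $q_k=\prod_{j=0}^{k-1}(p_{\delta}\circ\Phi_{js}).$ We prove by induction that
\begin{equation}\label{induction}
q_k\,\alpha_{ks}(a)=q_k\,(a\circ\Phi_{ks}),\quad a\in L_{\infty}(SX).
\end{equation}
The case $k=1$ is Lemma \ref{velocity}. If \eqref{induction} holds for $k,$ then $q_{k+1}=q_k\,\alpha_{ks}(p_{\delta}).$ Hence,
\[q_{k+1}\alpha_{(k+1)s}(a)=q_k\,\alpha_{ks}\big(p_{\delta}\,\alpha_s(a)\big)=q_k\,\alpha_{ks}\big(p_{\delta}\,(a\circ\Phi_s)\big)=q_{k+1}(a\circ\Phi_{(k+1)s}).\]
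This proves \eqref{induction}. Taking $k=l,$ we obtain
\[\|\alpha_t(a)-a\circ\Phi_t\|_{\tau}\leq2\|a\|_{L_{\infty}}\tau(1-q_l)^{\frac12}.\]
By \eqref{exhaust}, the right hand side tends to $0$ as $\delta\to0.$ Thus, $\alpha_t(a)=a\circ\Phi_t$ in $\mathcal{M}$ for all $t>0.$ By the group property, the same holds for all $t\in\mathbb{R}.$

Let $T\in\Pi_X.$ By Theorem \ref{symbol thm}, there is $S\in\Pi_X$ with $\sym(S)=\sym(T)\circ\Phi_t.$ The sequence in the definition of $\tau$ was arbitrary. Choose it so that it attains the upper limit in the definition of $\|\alpha_t(T)-S\|_{\ast}.$ Then
\[\|\alpha_t(T)-S\|_{\ast}=\|\alpha_t(T)-S\|_{\tau}=0.\]
Since $\alpha_t(T)-S\in\mathfrak{B},$ Lemma \ref{folner} shows that $\alpha_t(T)\in S+\mathcal{N}_X.$ This completes the proof.
\end{proof}

\section{Quantum ergodicity}\label{qe section}

The passage from Egorov Theorem to quantum ergodicity follows the standard route (see \cite{Zel96} for its $C^{\ast}$-algebraic form).

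\begin{proof}[Proof of Corollary \ref{qe}] Let $P$ be the orthogonal projection in $L_2(SX)$ onto the functions invariant under the geodesic flow. Let $c\in\mathbb{C}$ and let $S$ be a convex combination of the operators $\alpha_t(T).$ Since $\langle Se_k,e_k\rangle=\langle Te_k,e_k\rangle,$ we have
\[\sum_{0<\lambda_k\leq\lambda}|\langle Te_k,e_k\rangle-c|^2\leq\|(S-c)E_{\lambda}\|_{\HS}^2.\]
By Theorem \ref{egorov} and the mean ergodic theorem, $\sym(S)$ can be made arbitrarily close to $P\,\sym(T)$ in $L_2(SX).$ By Theorem \ref{symbol thm},
\begin{equation}\label{variance}
\limsup_{\lambda\to\infty}\frac1{N(\lambda)}\sum_{0<\lambda_k\leq\lambda}|\langle Te_k,e_k\rangle-c|^2\leq\|P\,\sym(T)-c\|_{L_2(SX)}^2.
\end{equation}
Ergodicity has not been used so far. If the flow is ergodic, then $P\,\sym(T)=\int\sym(T)\,d\mu,$ and the first assertion follows from \eqref{variance} and \eqref{weyl}. The second one follows by a diagonal argument applied to $T=M_f,$ with $f$ in a countable dense subset of $C(X).$
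\end{proof}

\begin{proof}[Proof of Corollary \ref{convex} \eqref{convexa}] Call a boundary point of $\Omega$ \textit{regular} if it has a unique supporting hyperplane. Almost every boundary point is regular. Hence, the billiard map is defined almost everywhere, and it preserves a finite measure. By Poincar\'e recurrence, almost every trajectory has finitely many reflections in bounded time, all of them at regular points.

Let $X$ be obtained by gluing two copies of $\overline{\Omega}$ along the boundary. This is a compact Alexandrov space without boundary \cite{Pet-glue}. Its tangent cone at a regular boundary point of $\Omega$ is $\mathbb{R}^n.$ A geodesic which reaches such a point from one copy of $\Omega$ continues along the reflected ray in the other copy. So, the billiard flow is the quotient of $\Phi_t$ by the involution which exchanges the copies.

The even and the odd parts of $W^{1,2}(X)$ are $W^{1,2}(\Omega)$ and $W^{1,2}_0(\Omega).$ Thus, the even extensions of a Neumann eigenbasis and the odd extensions of a Dirichlet eigenbasis, divided by $\sqrt2,$ form an orthonormal eigenbasis on $X.$ Let $f\in C(X)$ be even. Then $Pf$ is even, and it is constant by the ergodicity of the billiard flow. Apply \eqref{variance} with $T=M_f$ and $c=Pf.$ By the classical Weyl law, each of the two families has density $1/2$ in the eigenbasis on $X.$ Hence, the mean square of $\langle M_fe_k,e_k\rangle-c$ tends to $0$ along each family. We conclude as in the proof of Corollary \ref{qe}.
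\end{proof}

\begin{proof}[Proof of Corollary \ref{convex} \eqref{convexb}] It suffices to show that the billiard flow $\Phi^{\Omega}_t$ is ergodic on a dense $G_{\delta}$ set. We use the category argument given for polygons by Kerckhoff, Masur and Smillie \cite{KeMaSm}. For $a\in C_c(\mathbb{R}^2\times\mathbb{S}^1),$ let $a_{\Omega}$ be its mean over $\Omega\times\mathbb{S}^1.$ For $t>0,$ set
\[D_{a,t}(\Omega)=\Big\|\frac1t\int_0^ta\circ\Phi_s^{\Omega}\,ds-a_{\Omega}\Big\|_{L_2(\Omega\times\mathbb{S}^1)},\]
with respect to the normalised measure.

Let $\Omega_j\to\Omega.$ The supporting lines of $\Omega_j$ at points which tend to a regular point of $\partial\Omega$ converge to the tangent line there. Hence, almost every trajectory in $\Omega$ is the limit of the trajectories in $\Omega_j$ with the same initial data. By dominated convergence, $D_{a,t}$ is continuous. So, the set $U_{a,\epsilon}=\{\Omega:\inf_tD_{a,t}(\Omega)<\epsilon\}$ is open.

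Let $\Omega$ be a convex polygon with angles in $\pi\mathbb{Q}.$ The linear parts of the reflections in its sides generate a finite dihedral group $\Gamma.$ By \cite{KeMaSm}, the billiard flow on $\Omega\times\Gamma\xi$ is ergodic for almost every $\xi\in\mathbb{S}^1.$ Since $a$ is uniformly continuous, it follows that $\Omega\in U_{a,\epsilon}$ once $\Gamma$ is large enough. Such polygons are dense, so $U_{a,\epsilon}$ is dense.

Intersect these sets over rational $\epsilon>0$ and over a countable uniformly dense set of functions $a.$ By the Baire theorem, we obtain a dense $G_{\delta}$ set. For $\Omega$ in this set, the projection of each of these functions onto the invariant functions is constant. Hence, the billiard flow in $\Omega$ is ergodic.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFFGP} Ambrosio L., Figalli A., Friesecke G., Giannoulis J., Paul T. \textit{Semiclassical limit of quantum dynamics with rough potentials and well-posedness of transport equations with measure initial data.} Comm. Pure Appl. Math. \textbf{64} (2011), 1199--1242.
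\bibitem{AGS} Ambrosio L., Gigli N., Savar\'e G. \textit{Metric measure spaces with Riemannian Ricci curvature bounded from below.} Duke Math. J. \textbf{163} (2014), 1405--1490.
\bibitem{AHT} Ambrosio L., Honda S., Tewodrose D. \textit{Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^{\ast}(K,N)$ spaces.} Ann. Global Anal. Geom. \textbf{53} (2018), 97--119.
\bibitem{BNR} Bandara L., Nursultanov M., Rowlett J. \textit{Eigenvalue asymptotics for weighted Laplace equations on rough Riemannian manifolds with boundary.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021), 1843--1878.
\bibitem{Bedos} B\'edos E. \textit{On F{\o}lner nets, Szeg\H{o}'s theorem and other eigenvalue distribution theorems.} Exposition. Math. \textbf{15} (1997), 193--228.
\bibitem{BS} Birman M., Solomyak M. \textit{Spectral asymptotics of nonsmooth elliptic operators. I.} Trans. Moscow Math. Soc. \textbf{27} (1972), 1--52.
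\bibitem{BMS} Bru\`e E., Mondino A., Semola D. \textit{The metric measure boundary of spaces with lower Ricci curvature bounds.} Geom. Funct. Anal. \textbf{33} (2023), 593--636.
\bibitem{BBI} Burago D., Burago Yu., Ivanov S. \textit{A course in metric geometry.} Graduate Studies in Mathematics, \textbf{33}. American Mathematical Society, Providence, RI, 2001.
\bibitem{BGP} Burago Yu., Gromov M., Perelman G. \textit{A.~D.~Alexandrov spaces with curvature bounded below.} Russian Math. Surveys \textbf{47} (1992), no. 2, 1--58.
\bibitem{BDL} Burq N., Dehman B., Le Rousseau J. \textit{Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold.} Anal. PDE \textbf{17} (2024), 2683--2717.
\bibitem{CM} Cavalletti F., Mondino A. \textit{New formulas for the Laplacian of distance functions and applications.} Anal. PDE \textbf{13} (2020), 2091--2147.
\bibitem{CdV} Colin de Verdi\`ere Y. \textit{Ergodicit\'e et fonctions propres du laplacien.} Comm. Math. Phys. \textbf{102} (1985), 497--502.
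\bibitem{Connes-action} Connes A. \textit{The action functional in noncommutative geometry.} Comm. Math. Phys. \textbf{117} (1988), 673--683.
\bibitem{Connes-spectral} Connes A. \textit{Geometry from the spectral point of view.} Lett. Math. Phys. \textbf{34} (1995), 203--238.
\bibitem{GeLe} G\'erard P., Leichtnam E. \textit{Ergodic properties of eigenfunctions for the Dirichlet problem.} Duke Math. J. \textbf{71} (1993), 559--607.
\bibitem{Gigli} Gigli N. \textit{Nonsmooth differential geometry.} Mem. Amer. Math. Soc. \textbf{251} (2018), no. 1196.
\bibitem{GoLe} Golse F., Leichtnam E. \textit{Applications of Connes' geodesic flow to trace formulae in noncommutative geometry.} J. Funct. Anal. \textbf{160} (1998), 408--436.
\bibitem{HM} Hekkelman E., McDonald E. \textit{A noncommutative integral on spectrally truncated spectral triples, and a link with quantum ergodicity.} J. Funct. Anal. \textbf{289} (2025).
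\bibitem{JSS} Jakobson D., Safarov Yu., Strohmaier A. \textit{The semiclassical theory of discontinuous systems and ray-splitting billiards.} Amer. J. Math. \textbf{137} (2015), 859--906.
\bibitem{KLPS} Kalton N., Lord S., Potapov D., Sukochev F. \textit{Traces of compact operators and the noncommutative residue.} Adv. Math. \textbf{235} (2013), 1--55.
\bibitem{KLP} Kapovitch V., Lytchak A., Petrunin A. \textit{Metric-measure boundary and geodesic flow on Alexandrov spaces.} J. Eur. Math. Soc. \textbf{23} (2021), 29--62.
\bibitem{KeMaSm} Kerckhoff S., Masur H., Smillie J. \textit{Ergodicity of billiard flows and quadratic differentials.} Ann. of Math. (2) \textbf{124} (1986), 293--311.
\bibitem{Ketterer} Ketterer C. \textit{Obata's rigidity theorem for metric measure spaces.} Anal. Geom. Metr. Spaces \textbf{3} (2015), 278--295.
\bibitem{Klee} Klee V. \textit{Some new results on smoothness and rotundity in normed linear spaces.} Math. Ann. \textbf{139} (1959), 51--63.
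\bibitem{Kor} Kordyukov Y. \textit{Classical and quantum ergodicity on orbifolds.} Russ. J. Math. Phys. \textbf{19} (2012), 307--316.
\bibitem{KSZ} Kordyukov Y., Sukochev F., Zanin D. \textit{$C^{\ast}$-algebraic approach to the principal symbol. III.} arXiv:2309.04500.
\bibitem{KMS} Kuwae K., Machigashira Y., Shioya T. \textit{Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces.} Math. Z. \textbf{238} (2001), 269--316.
\bibitem{Laz} Lazutkin V. \textit{The existence of caustics for a billiard problem in a convex domain.} Math. USSR-Izv. \textbf{7} (1973), 185--214.
\bibitem{McD} McDonald E. \textit{Connes' trace theorem and the log-polyhomogeneous calculus for Carnot manifolds.} arXiv:2601.17794.
\bibitem{OS} Otsu Y., Shioya T. \textit{The Riemannian structure of Alexandrov spaces.} J. Differential Geom. \textbf{39} (1994), 629--658.
\bibitem{PP} Perelman G., Petrunin A. \textit{Quasigeodesics and gradient curves in Alexandrov spaces.} Preprint.
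\bibitem{Pet-glue} Petrunin A. \textit{Applications of quasigeodesics and gradient curves.} Comparison geometry, 203--219, Math. Sci. Res. Inst. Publ., \textbf{30}, Cambridge University Press, Cambridge, 1997.
\bibitem{Pet} Petrunin A. \textit{Alexandrov meets Lott-Villani-Sturm.} M\"unster J. Math. \textbf{4} (2011), 53--64.
\bibitem{Ponge} Ponge R. \textit{A noncommutative geometric approach to Birman-Solomyak's Weyl laws, with applications to Connes' trace theorem.} arXiv:2612.02054.
\bibitem{Savare} Savar\'e G. \textit{Self-improvement of the Bakry-\'Emery condition and Wasserstein contraction of the heat flow in $\mathrm{RCD}(K,\infty)$ metric measure spaces.} Discrete Contin. Dyn. Syst. \textbf{34} (2014), 1641--1661.
\bibitem{Shn} Shnirelman A. \textit{Ergodic properties of eigenfunctions.} Uspekhi Mat. Nauk \textbf{29} (1974), no. 6, 181--182.
\bibitem{Sturm} Sturm K.-T. \textit{Analysis on local Dirichlet spaces. III. The parabolic Harnack inequality.} J. Math. Pures Appl. \textbf{75} (1996), 273--297.
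\bibitem{DAO1} Sukochev F., Zanin D. \textit{A $C^{\ast}$-algebraic approach to the principal symbol. I.} J. Operator Theory \textbf{80} (2018), 481--522.
\bibitem{Sullivan} Sullivan D. \textit{Hyperbolic geometry and homeomorphisms.} Geometric topology, 543--555, Academic Press, New York, 1979.
\bibitem{Zel87} Zelditch S. \textit{Uniform distribution of eigenfunctions on compact hyperbolic surfaces.} Duke Math. J. \textbf{55} (1987), 919--941.
\bibitem{Zel96} Zelditch S. \textit{Quantum ergodicity of $C^{\ast}$ dynamical systems.} Comm. Math. Phys. \textbf{177} (1996), 507--528.
\bibitem{ZeZw} Zelditch S., Zworski M. \textit{Ergodicity of eigenfunctions for ergodic billiards.} Comm. Math. Phys. \textbf{175} (1996), 673--682.
\bibitem{ZZ} Zhang H.-C., Zhu X.-P. \textit{Ricci curvature on Alexandrov spaces and rigidity theorems.} Comm. Anal. Geom. \textbf{18} (2010), 503--553.
\bibitem{ZZ-Weyl} Zhang H.-C., Zhu X.-P. \textit{Weyl's law on $\mathrm{RCD}^{\ast}(K,N)$ metric measure spaces.} Comm. Anal. Geom. \textbf{27} (2019), 1869--1914.
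\end{thebibliography}

\end{document}
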